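\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{enumitem}
\setlist{itemsep=0pt,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\cum}{\mathop{\mathrm{cum}}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\dif}{\mathsf{dif}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A nearly logarithmic query lower bound\\ for local decoding from deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many symbols a local decoder must read when a constant fraction of the codeword has been deleted, and the code is allowed to be arbitrarily long. For messages of $k$ bits, a polylogarithmic number of adaptive queries is enough [Ostrovsky and Paskin-Cherniavsky, ICITS 2015]. A lower bound of $\Omega(\log k/\log\log k)$ was known for short codes [Blocki, Cheng, Grigorescu, Li, Zheng and Zhu, FOCS 2021]. For codes of unrestricted length, it was known that no constant number of queries is enough [Gupta, STOC 2024].

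We prove that $\Omega(\log k/\log\log k)$ queries are necessary at every codeword length, even for adaptive decoders. The optimal query complexity of local decoding from deletions is therefore $(\log k)^{\Theta(1)}$. The bound extends to locally correctable codes and to strong relaxed locally decodable codes for insertions and deletions. The proof hides the indexes of the codeword behind random runs of dummy symbols, an idea from the lower bound for testing Dyck languages of [Fischer, Magniez and Starikovskaya, SODA 2018]. We place the runs according to the codeword, and pay for each of them with the energy that it removes from the low-order cumulants of the received word.
\end{abstract}

\section{Introduction}
\subsection{Background}
A locally decodable code (LDC) allows any one bit of a $k$-bit message to be recovered from a few queries to a corrupted codeword~\cite{KT00}. When the corruptions are substitutions, length can be traded for locality: the Hadamard code has length $2^k$ and is decodable with two queries. This relies on the decoder knowing which symbol of the codeword each query reaches. Insertions and deletions take that knowledge away.

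Ostrovsky and Paskin-Cherniavsky~\cite{OP15} introduced LDCs for insertions and deletions (\emph{insdel LDCs}), and constructed them with $(\log k)^{O(1)}$ adaptive queries. Block et al.~\cite{BBGKZ20} gave a second construction, and conjectured that a constant number of queries is impossible at any length. Blocki et al.~\cite{BCGLZZ21} then proved that a binary insdel LDC with $q\ge4$ adaptive queries has length $n\ge\exp\bigl(\Omega(k^{1/(2q-4)}/q^2)\bigr)$. This forces $q=\Omega(\log k/\log\log k)$ when $n$ is polynomial in $k$. The bound fades as the code gets longer, and for $n=\exp(k^{\delta})$ it only forces $q=\Omega(1/\delta)$. Gupta~\cite{Gup24} proved the conjecture of~\cite{BBGKZ20}, even for deletions alone. Her theorem says that $q$ must tend to infinity with $k$, and states no rate of growth.

\subsection{Motivation and our results}
These results leave the query complexity of local decoding from deletions anywhere between $\omega(1)$ and $(\log k)^{O(1)}$. In particular they leave room for a very long code, a counterpart of the Hadamard code, that needs far fewer queries than any short one. We show that the lower bound known for codes of polynomial length holds for all codes.

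\begin{enumerate}
\item Suppose that a code over an alphabet of size $\sigma$ can be decoded from an $\eps$-fraction of deletions, with $q$ adaptive queries and success probability $1/2+\eta$. We prove (Corollary~\ref{cor:ldc}) that, whatever its length,
\[
\eta^2k\le\Bigl(\frac{\sigma q\log k}{\eps}\Bigr)^{O(q)}.
\]
Hence $q=\Omega(\log k/\log\log k)$, and this remains true when $\sigma$ and $1/\eps$ are polylogarithmic in $k$ and $\eta=k^{-1/3}$. Together with~\cite{OP15,BBGKZ20}, this shows that the optimal number of queries is $(\log k)^{\Theta(1)}$ for every small enough constant $\eps$.
\item Our argument only needs the decoder to succeed on average over the message and the index (Theorem~\ref{th:main}). We deduce the same lower bound for the strong relaxed insdel LDCs of~\cite{BBCGLZZ23}, where a lower bound on the length was proved for constant $q$. Through a reduction from~\cite{BCGLZZ21}, the bound also applies to insdel locally correctable codes (Corollary~\ref{cor:others}).
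\end{enumerate}

We do not determine the exponent of $\log k$. Also, our deletions depend on the codeword and on the decoding algorithm. This is allowed in the standard adversarial model, but we make no claim about oblivious channels or private-key codes.

\subsection{Overview of the paper}
\paragraph{Hiding the indexes.}
In their lower bound for \textsc{Truestring equivalence} and Dyck languages, Fischer, Magniez and Starikovskaya~\cite{FMS18} scatter dummy characters through a string, so that an algorithm cannot tell which meaningful symbol it is querying. The dummies are placed in a mirrored fashion, so a surplus in one half is offset in the other. (Those testing problems have since been taken further in~\cite{Str26,JPR26}.) We turn this idea into a deletion channel. To hide the position of a part of the codeword up to an error $\lambda$, we move it by a random amount below $\lambda$, lengthening a run of dummy symbols on one side and shortening a run on the other. The runs can be made by deletions, because every string has a long constant subsequence.

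\textit{Where to put the dummies.} In~\cite{FMS18} the underlying string is random, whereas here the designer of the code chooses it. There are $\log n$ possible scales $\lambda$, with $n$ unrelated to $k$, so we cannot afford frequent runs at all of them. In Section~\ref{sec:channel} we attach to each part of the string a vector-valued \emph{signature}, which records its cumulants of order at most $q$. Algorithm~\ref{alg:channel} scans the codeword, and inserts a run of length about $\lambda$ whenever the signature has accumulated a unit of squared variation at scale $\lambda$.

\paragraph{Paying for the dummies.}
A random shift averages the signature, and so removes energy from it. The energy removed is enough to pay for the runs. But a shift also creates energy, because all the symbols that move together become correlated. The main step of the analysis (Section~\ref{sec:analysis}) shows that the total energy created is a small fraction of the total length of the runs. Two facts are behind this. Every new cumulant is a product of at least two fluctuations, and cumulants created at different scales are almost orthogonal (Lemma~\ref{lm:cross}).

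\textit{From signatures to a lower bound.} At the end, the expected output of the decoder for bit $i$ is the inner product of a vector that depends on the codeword with a vector that depends on $i$. Both norms are bounded independently of $n$, and the Cauchy--Schwarz inequality then bounds $k$ (Section~\ref{sec:lb}). No approximation is made on the way, which is why adaptivity costs only a factor $\sigma^{O(q)}$.

\paragraph{Other ideas that we borrow.}
Random deletions at many scales were used against local decoders in~\cite{BCGLZZ21}, and nested random shifts appear in the edit distance lower bounds of~\cite{AKO10}. The closest work is~\cite{Gup24}, where a variance potential selects, for the whole code, the scales to be corrupted. Our energy argument descends from that one. The new ingredients are the exact representation by cumulants and the local choice of scales. Section~\ref{sec:cells} adapts the dyadic decomposition of the Rademacher--Menshov theorem, and Lemma~\ref{lm:packing} is a Carleson-type packing estimate. The last step is the usual bound on the Rademacher complexity of a ball in a Hilbert space~\cite{BM02}.

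\section{Preliminaries}
\subsection{Basic definitions and some reductions}\label{sec:defs}
Logarithms are binary, and $X\lesssim Y$ means that $X\le KY$ for an absolute constant $K$. The alphabet $\Sigma$ has size $\sigma\ge2$. Messages lie in $\{-1,1\}^k$ with $k\ge2$, and $0<\eps<1$. We put $n'=\lceil(1-\eps)n\rceil$, and assume without loss of generality that $q\ge2$.

\begin{definition}[Deletion LDC]
A map $\Enc:\{-1,1\}^k\to\Sigma^n$ is a \emph{$(q,\eps,\eta)$-deletion LDC} if there is a randomized decoder with the following property. For every message $x$, every $i\in[k]$ and every subsequence $y$ of $\Enc(x)$ of length at least $(1-\eps)n$, the decoder, given $i$ and $|y|$, makes at most $q$ adaptive queries to $y$ and outputs $x_i$ with probability at least $1/2+\eta$.
\end{definition}

An insdel LDC must handle every $y$ obtained by at most $\eps n$ insertions and deletions, so it is in particular a deletion LDC. In an insdel \emph{locally correctable code} (LCC), the encoding is injective and the decoder must recover any requested symbol of $\Enc(x)$. In a \emph{strong relaxed} insdel LDC~\cite{BBCGLZZ23}, the decoder may also answer $\bot$. For every $i$ it must answer $x_i$ or $\bot$ with probability at least $1/2+\eta$. For a $\zeta$-fraction of the indexes $i$, which may depend on $x$ and $y$, it must answer $x_i$ with probability at least $1/2+\eta$.

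\begin{definition}[Channel, advantage]
A \emph{channel} maps each $c\in\Sigma^n$ to a random subsequence of $c$ of length $n'$. Let $D_1,\dots,D_k$ be randomized algorithms that query a string in $\Sigma^{n'}$ and output $\pm1$. Their \emph{advantage} for $\Enc$ against a channel is $\E[x_iD_i(y)]$, where $x$ and $i$ are uniform and $y$ is the output of the channel on $\Enc(x)$.
\end{definition}

\begin{lemma}\label{lm:red}
A $(q,\eps,\eta)$-deletion LDC has $q$-query decoders with advantage at least $2\eta$ against every channel. A strong relaxed insdel LDC has $O(q\eta^{-2}\log(2/\zeta))$-query decoders with advantage at least $\zeta/2$ against every channel.
\end{lemma}
\begin{proof}
The first claim is immediate. For the second, run the relaxed decoder $O(\eta^{-2}\log(2/\zeta))$ times. Output a sign if more than half of the runs return it, and a random sign otherwise. By Hoeffding's inequality, $\E[x_iD_i(y)]$ is at least $-\zeta/8$ for every $i$, and at least $1-\zeta/4$ for a $\zeta$-fraction of the indexes.
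\end{proof}

\begin{lemma}[\cite{BCGLZZ21}]\label{lm:lcc}
An insdel LCC with message length $k$ yields an insdel LDC with the same alphabet, number of queries, error rate and success probability. For a constant error rate, its message length is $\Omega(k)$.
\end{lemma}

From now on we fix decoders $D_1,\dots,D_k$ that make at most $q$ queries each. We identify the symbols of $\Sigma$ with the standard basis of $\R^\Sigma$, and call the zero vector the \emph{blank}. A \emph{pattern} $Q$ is a finite set of integers, each $j\in Q$ carrying a label $b_j\in\Sigma$. We write $y^Q=\prod_{j\in Q}\ip{y(j)}{b_j}$. A decision tree of depth $q$ has at most $\sigma^q$ leaves, and the indicator of each leaf has the form $y^Q$. Averaging over the coins of $D_i$ gives, for all $y\in\Sigma^{n'}$,
\begin{equation}\label{eq:poly}
\E D_i(y)=\sum_{Q\subseteq[n'],\ |Q|\le q}p_i(Q)\,y^Q,\qquad\text{where}\quad\sum_Q|p_i(Q)|\le\sigma^q .
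\end{equation}

For a function $F$ from $\Z$ to a Hilbert space, we write $\nabla F(z)=F(z)-F(z-1)$ and $\|F\|^2=\sum_z\|F(z)\|^2$.

\subsection{Cumulants}
The joint cumulant of bounded real random variables $X_1,\dots,X_m$ is
\begin{equation}\label{eq:cum}
\kappa(X_1,\dots,X_m)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\E\prod_{j\in B}X_j ,
\end{equation}
where $\pi$ ranges over the partitions of $[m]$. We use the following standard facts. Cumulants are multilinear, and are additive over sums of independent random vectors. For $m\ge2$ they do not change when constants are added to the variables. Writing $X_B$ for the tuple $(X_j)_{j\in B}$, we have for every random variable $u$
\begin{equation}\label{eq:total}
\E\prod_jX_j=\sum_\pi\prod_{B\in\pi}\kappa(X_B),\qquad
\kappa(X_1,\dots,X_m)=\sum_\pi\kappa\bigl(\kappa(X_B\mid u):B\in\pi\bigr).
\end{equation}
The second identity is the law of total cumulance~\cite{Bri69}. For a random function $Y$ with values in $\R^\Sigma$ and a nonempty pattern $Q$, we let $\kappa(Y;Q)$ be the joint cumulant of the variables $\ip{Y(j)}{b_j}$, $j\in Q$.

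For random vectors $\xi_1,\dots,\xi_m$, formula~\eqref{eq:cum} with tensor products defines a tensor $\cum(\xi_1,\dots,\xi_m)$. Its inner product with $v_1\otimes\dots\otimes v_m$ is $\kappa(\ip{\xi_1}{v_1},\dots,\ip{\xi_m}{v_m})$.

\begin{observation}\label{obs:omega}
Let $u$ be uniform in an interval $U$ of $\lambda$ integers. There is a function $\omega_U:\Z^m\to\R$, supported in $U^m$, such that for all vector-valued functions $\xi_1,\dots,\xi_m$,
\[
\cum\bigl(\xi_1(u),\dots,\xi_m(u)\bigr)=\sum_{u_1,\dots,u_m}\omega_U(u_1,\dots,u_m)\,\xi_1(u_1)\otimes\dots\otimes\xi_m(u_m).
\]
Moreover $\|\omega_U\|_1\le m^m$ and $\|\omega_U-\omega_{U+1}\|_1\le(2m/\lambda)\,m^m$.
\end{observation}
\begin{proof}
A partition $\pi$ contributes $\pm(|\pi|-1)!$ times the law of a vector that takes an independent uniform value in $U$ on each block. Replacing $U$ by $U+1$ changes this law by at most $2m/\lambda$ in $\ell_1$. Finally, $\sum_\pi(|\pi|-1)!\le m^m$.
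\end{proof}

\subsection{Offset preprocessing}\label{sec:cells}
The decoders can use $n$ different distances between their queries. We organize these distances in a tree that is balanced according to how often they are used. Let $\Delta(Q)$ consist of the elements of $Q$ and their positive differences, so that $|\Delta(Q)|\le q^2$. For $d\in[n]$ put
\[
\nu(d)=\frac1{kq^2\sigma^q}\sum_{i=1}^k\ \sum_{Q:\,d\in\Delta(Q)}|p_i(Q)| .
\]
By~\eqref{eq:poly}, the measure $\nu$ has total mass at most $1$.

The root of the tree is $[n]$. An interval with at least two elements has up to three children: the singleton formed by a $\nu$-median of the interval, and the nonempty parts to its left and to its right. The vertices other than the root are called \emph{cells}. A vertex of depth $r$ that is not a singleton has mass at most $2^{-r}$, and so
\begin{equation}\label{eq:mass}
\nu(C)\le2^{1-r}\quad\text{for every cell $C$ of depth $r$.}
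\end{equation}
We write $C^+$ for the parent of $C$, and $o_C=\min C$. Put
\[
R=\lceil\log(2kq^2)\rceil,\qquad w_r=2^{-r/(2qR)},\qquad A=3qR,
\]
so that $\sum_{r\ge1}w_r\le A$. The \emph{weight} $w_C$ of a cell of depth $r$ is $w_r$.

Let $G$ be the Euclidean space with two orthonormal basis vectors $\val_C$ and $\dif_C$ for each cell $C$. For $d\in[n]$ let
\[
\beta(d)=\sum_{C\ni d}w_C^{-1/2}(\val_C+\dif_C).
\]
For an integer $1\le\lambda<n$, call a cell \emph{$\lambda$-top} if $|C|\le\lambda<|C^+|$. For a Hilbert space $H$ and a function $F:\Z\to H$, define $\Gamma_\lambda F:\Z\to G\otimes H$ by
\[
\Gamma_\lambda F(z)=\sum_{C\ \lambda\text{-top}}\sqrt{w_C}\,\val_C\otimes F(z+o_C)
+\sum_{|C^+|\le\lambda}\sqrt{w_C}\,\dif_C\otimes\bigl(F(z+o_C)-F(z+o_{C^+})\bigr).
\]
The map $\Gamma_\lambda$ is linear and commutes with translations.

\begin{lemma}\label{lm:cells}
The following hold for every $z\in\Z$.
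\begin{enumerate}[label=(\alph*)]
\item $\ip{\Gamma_\lambda F(z)}{\beta(d)\otimes v}=\ip{F(z+d)}{v}$ for all $d\in[n]$ and $v\in H$.
\item Any $\lambda$ consecutive integers contain $o_C$ for at most six $\lambda$-top cells $C$ of each depth.
\item $\sum_{|C^+|\le\lambda'}w_C\|F(z+o_C)-F(z+o_{C^+})\|^2\le3A\lambda'\|\nabla F\|^2$ for every $\lambda'\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Exactly one cell containing $d$ is $\lambda$-top. The differences along the path from that cell down to $\{d\}$ telescope, which gives (a). For (b), the parents of the $\lambda$-top cells of one depth are disjoint and longer than $\lambda$. At most two of them meet the given integers, and each has at most three children. For (c), the squared norm in the term of $C$ is at most $\lambda'\sum_{d\in C^+}\|\nabla F(z+d)\|^2$, and parents of one depth are disjoint.
\end{proof}

\subsection{Vectors for patterns}\label{sec:patterns}
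Let $0<\gamma\le1/10$ be a small absolute constant. The constants hidden by $\lesssim$ will not depend on $\gamma$. Put
\[
\alpha=\gamma\sqrt{\eps/\sigma},\qquad\theta=\frac{\alpha}{q^3\sqrt A}.
\]
Let $\mathcal T$ be the smallest set that contains $\Sigma$ and contains the tuple $(\tau_1;\mathsf g_2,\tau_2;\dots;\mathsf g_m,\tau_m)$ whenever $2\le m\le q$, each $\tau_l$ is in $\mathcal T$, and each $\mathsf g_l$ is a basis vector of $G$. We call $\mathsf g_2$ the \emph{key} of the tuple. From now on $H=\ell_2(\mathcal T)$, so that
\[
H=\R^\Sigma\oplus\bigoplus_{m=2}^qH\otimes(G\otimes H)^{\otimes(m-1)}.
\]
We assign a vector $\psi(Q)\in H$ to every nonempty pattern of size at most $q$ and diameter less than $n$. If $Q$ is a single position with label $b$, then $\psi(Q)=\theta^{-1}b$. Otherwise
\[
\psi(Q)=\sum_{B_1,\dots,B_m}\theta^{1-m}\,\psi(B_1)\otimes\beta(d_2)\otimes\psi(B_2)\otimes\dots\otimes\beta(d_m)\otimes\psi(B_m).
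\]
The sum is over the partitions of $Q$ into $m\ge2$ blocks, listed by increasing minimum, and $d_l=\min B_l-\min Q$. Translating $Q$ does not change $\psi(Q)$.

\section{A channel that hides indexes}\label{sec:channel}
In this section and the next we assume that $\alpha^2n\ge2$, and let $\Lambda=2^L$ be the largest power of two not exceeding $\alpha^2n$. We construct a channel (Algorithm~\ref{alg:channel}) with the following guarantee, which is proved in Section~\ref{sec:analysis}.

\begin{theorem}\label{th:channel}
On every input $c\in\Sigma^n$, Algorithm~\ref{alg:channel} outputs a random subsequence $y$ of $c$ of length $n'$. There is a vector $\Phi(c)\in G\otimes H$ with $\|\Phi(c)\|^2\lesssim A$ such that, for every nonempty pattern $Q\subseteq[n']$ of size at most $q$,
\[
\kappa(y;Q)=\ip{\Phi(c)}{\beta(\min Q)\otimes\psi(Q)}.
\]
\end{theorem}

\subsection{Layouts and random shifts}
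\begin{definition}[Layout, group]
A \emph{layout} is a sequence of nonempty words, called \emph{cores}, in which consecutive cores are separated by an \emph{inner junction}. An inner junction has a \emph{rank} $\rho\in[L]$, and is a run of $2^{\rho+1}$ copies of one symbol. We write the layout on $\Z$ from position $1$ and put blanks elsewhere, obtaining $y_0:\Z\to\R^\Sigma$. The two infinite runs of blanks are the \emph{outer junctions}, and have rank $L$.

For $s\in[L]$, an \emph{$s$-group} $g$ is a maximal sequence of consecutive cores with no junction of rank at least $s$ between them. Its \emph{level} is $s(g)=s$, and we put $\lambda_g=2^s$. If its cores begin at position $a$ and end at position $a'$, its \emph{range} is $I_g=[a,a'+2\lambda_g]$. We write $h\prec g$ if $h$ is a group of lower level contained in $g$.
\end{definition}

The $1$-groups are the single cores. The last $2\lambda_g$ positions of $I_g$ belong to the junction that follows $g$. In particular, groups of the same level have disjoint ranges.

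Every group $g$ draws an independent uniform \emph{shift} $u_g\in\{0,\dots,\lambda_g-1\}$. Each core moves to the right by the sum of the shifts of the $L$ groups containing it, which is less than $2\Lambda$. The junctions stretch or shrink to fill the gaps, and we call the resulting random function $Y$. The two cores next to an inner junction of rank $\rho$ share all their groups above level $\rho$, so their displacements differ by less than $2^{\rho+1}$. The new length of the junction is therefore positive and less than $2^{\rho+2}$.

Let $y_g$ agree with $y_0$ on $[a,a']$, and continue on each side with the symbol of the adjoining junction. Let $Z_g$ be obtained from $y_g$ by applying only the shifts of the groups $h\prec g$, and let $Y_g=Z_g(\cdot-u_g)$. The function $Y_g$ is constant on each side of $I_g$. Hence, if an $(s+1)$-group $g$ consists of the $s$-groups $h_1,\dots,h_p$, separated by junctions with symbols $b_1,\dots,b_{p-1}$, then
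\begin{equation}\label{eq:add}
y_g=\sum_jy_{h_j}-\sum_jb_j\qquad\text{and}\qquad Z_g=\sum_jY_{h_j}-\sum_jb_j ,
\end{equation}
where the functions $Y_{h_j}$ are independent. The same identities express $y_0$ and $Y$ in terms of the $L$-groups.

\subsection{Signatures}
Let $M_sF(z)=2^{-s}\sum_{u=0}^{2^s-1}F(z-u)$, and let $T_{r,s}=M_sM_{s-1}\cdots M_{r+1}$, with $T_{s,s}$ the identity. These operators do not increase norms, and they commute with $\nabla$. We have
\begin{equation}\label{eq:grad}
\nabla M_sF=2^{-s}\bigl(F-F(\cdot-2^s)\bigr).
\end{equation}

\begin{definition}[Signature, injection]
Let $g$ be an $s$-group and $\lambda=2^s$. Its \emph{signature} $F_g:\Z\to H$ and its \emph{injection} $N_g:\Z\to H$ are defined by induction on $s$:
\begin{align}
F_g&=\theta\,T_{0,s-1}\,y_g+\sum_{h\prec g}T_{s(h),s-1}N_h,\label{eq:sig}\\
N_g(t)&=\sum_{m=2}^q\theta^{m-1}\cum\bigl(F_g(t-u),\ \Gamma_\lambda F_g(t-u),\dots,\Gamma_\lambda F_g(t-u)\bigr).\notag
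\end{align}
Here $u$ is uniform in $\{0,\dots,\lambda-1\}$, and the $m$-th cumulant has $m$ arguments.
\end{definition}

For the whole layout, let $N_s$ be the sum of the injections of the $s$-groups, and put
\begin{equation}\label{eq:global}
F_1=\theta y_0,\qquad F_{s+1}=M_sF_s+N_s\quad(1\le s\le L).
\end{equation}
These functions have finite support. By~\eqref{eq:add} and~\eqref{eq:sig}, for $s\le L$ the function $F_s$ differs by a constant from the sum of the signatures of the $s$-groups.

\begin{lemma}\label{lm:rep}
For every pattern $Q$ on which $\psi$ is defined, $\kappa(Y;Q)=\ip{F_{L+1}(\min Q)}{\psi(Q)}$.
\end{lemma}
\begin{proof}
Write $t=\min Q$. We show by induction on $s$ that, for every $s$-group $g$ and all $Q$,
\[
\kappa(Z_g;Q)=\ip{F_g(t)}{\psi(Q)}\qquad\text{and}\qquad\kappa(Y_g;Q)=\ip{(M_sF_g+N_g)(t)}{\psi(Q)}.
\]
For $s=1$ the first identity holds because $Z_g=y_g$ is deterministic, and $\psi(Q)$ is orthogonal to $\R^\Sigma$ when $|Q|\ge2$.

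Assume the first identity for $g$, and apply the law of total cumulance with $u=u_g$. The partition with one block contributes $\E_u\,\kappa(Z_g;Q-u)=\ip{M_sF_g(t)}{\psi(Q)}$. A partition into $m\ge2$ blocks contributes the joint cumulant, over $u$, of the variables $\kappa(Z_g;B_l-u)$. For $l=1$ this variable is $\ip{F_g(t-u)}{\psi(B_1)}$. For $l\ge2$, by Lemma~\ref{lm:cells}(a), it is
\[
\ip{F_g(t+d_l-u)}{\psi(B_l)}=\ip{\Gamma_{\lambda_g}F_g(t-u)}{\beta(d_l)\otimes\psi(B_l)}.
\]
These contributions add up to $\ip{N_g(t)}{\psi(Q)}$, which proves the second identity.

The first identity at level $s+1$ follows from the second at level $s$, by~\eqref{eq:add} and the additivity of cumulants. Indeed, $F_g=\sum_j(M_sF_{h_j}+N_{h_j})-\theta\sum_jb_j$, and the constant affects only patterns of size one. The same step, applied to the $L$-groups, gives the lemma.
\end{proof}

\begin{definition}[Energy]
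The \emph{energy} of a group $g$ is $E_g=\lambda_g\|\nabla F_g\|^2$, and $g$ is \emph{tame} if $E_g\le9$. Its \emph{local energy} is
\[
e_g(z)=\lambda_g\sum_{z-\lambda_g<z'\le z}\|\nabla F_g(z')\|^2 .
\]
\end{definition}

Note that $\sum_ze_g(z)=\lambda_gE_g$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:local}
\|F_g(z-u)-F_g(z)\|^2\le e_g(z)\qquad\text{for }0\le u\le\lambda_g .
\end{equation}

\begin{observation}\label{obs:support}
The functions $\nabla F_g$, $e_g$, $N_g$ and $\nabla N_g$ vanish outside $I_g$.
\end{observation}
\begin{proof}
We use induction on $s=s(g)$. The function $\nabla y_g$ is supported in $[a,a'+1]$, and $\nabla N_h$ is supported in $[a,a'+2\lambda_h]$ for $h\prec g$. The operator $T_{r,s-1}$ extends a support to the right by at most $2^s-2^{r+1}$. By~\eqref{eq:sig}, $\nabla F_g$ is supported in $[a,a'+\lambda_g]$, and so $e_g$ is supported in $I_g$. If $e_g(t)=0$, then $F_g$ is constant on $[t-\lambda_g,t]$, which gives $N_g(t)=N_g(t-1)=0$.
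\end{proof}

For a cell $C$, we write $N_g^C(t)$ for the projection of $N_g(t)$ on the tuples with key $\val_C$.

\begin{lemma}\label{lm:inj}
Let $g$ be tame and $\lambda=\lambda_g$. The following hold for every $t$.
\begin{enumerate}[label=(\alph*)]
\item $\|N_g(t)\|^2+\lambda^2\|\nabla N_g(t)\|^2\lesssim\alpha^2e_g(t)$.
\item For $1\le\lambda'\le\lambda$, the projection of $N_g(t)$ on the tuples with a key $\dif_C$ such that $|C^+|\le\lambda'$ has squared norm $\lesssim\alpha^2(\lambda'/\lambda)\,e_g(t)$.
\item $\|N_g^C(t)\|^2\lesssim\alpha^2(w_C/A)\,e_g(t)\,e_g(t+o_C)$ for every cell $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $f_u=F_g(\cdot-u)-F_g$ for $0\le u\le\lambda$, and $U=\{0,\dots,\lambda-1\}$. Subtracting constants inside the cumulants and using Observation~\ref{obs:omega}, we get
\[
N_g(t)=\sum_{m=2}^q\theta^{m-1}\sum_{u_1,\dots,u_m}\omega_U(u_1,\dots,u_m)\,f_{u_1}(t)\otimes\Gamma_\lambda f_{u_2}(t)\otimes\dots\otimes\Gamma_\lambda f_{u_m}(t).
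\]
The same expression with $\omega_{U+1}$ in place of $\omega_U$ equals $N_g(t-1)$.

By~\eqref{eq:local}, $\|f_u(z)\|^2\le e_g(z)$. By Lemma~\ref{lm:cells}(b), the sum of $e_g(t+o_C)$ over the $\lambda$-top cells of one depth is at most $6E_g\le54$. Also $\|\nabla f_u\|^2\le4E_g/\lambda\le36/\lambda$. With Lemma~\ref{lm:cells}(c), this gives $\|\Gamma_\lambda f_u(t)\|^2\le54A+108A=162A$. Therefore
\[
\|N_g(t)\|\le\sqrt{e_g(t)}\sum_{m=2}^qm^m\bigl(\theta\sqrt{162A}\bigr)^{m-1}
\le q\sqrt{e_g(t)}\sum_{m\ge2}\Bigl(\frac{13\alpha}{q^2}\Bigr)^{m-1}\lesssim\frac\alpha q\sqrt{e_g(t)} .
\]
For $\nabla N_g(t)$ the same bound holds with an extra factor $2q/\lambda$, by Observation~\ref{obs:omega}. This proves (a). The projections in (b) and (c) act only on the factor $\Gamma_\lambda f_{u_2}(t)$. They replace the bound $162A$ for this factor by $108A\lambda'/\lambda$ and by $w_C\,e_g(t+o_C)$, respectively.
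\end{proof}

\subsection{Choosing the layout}
The layout is built from left to right. At any moment, the $L$ groups that contain the last core are \emph{open} and the others are \emph{closed}. The signature and the injection of a closed group are already determined. For an open group $g$, define the \emph{provisional signature} $\hat F_g$ by~\eqref{eq:sig} with two changes: $y_g$ is continued to the right by the last symbol written, and the sum is restricted to closed groups $h$. The \emph{load} of $g$ is $\sqrt{\lambda_g}\,\|\nabla\hat F_g\|$.

\begin{algorithm}[ht]
\caption{The deletion channel}\label{alg:channel}
Input: string $c\in\Sigma^n$
\begin{enumerate}
\item Start the first core with the first symbol of $c$
\item While more than $4\sigma\Lambda$ symbols of $c$ are unread:
\begin{enumerate}
\item If some open group has load at least $2$:
\begin{enumerate}
\item Let $\rho$ be the highest level of such a group
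\item Read the next $\sigma2^{\rho+2}$ symbols of $c$, and let $b$ be a most frequent one among them
\item Append a junction of rank $\rho$ with symbol $b$, which closes the open groups of levels $1,\dots,\rho$, and start a new core
\end{enumerate}
\item Read the next symbol of $c$ and append it to the last core
\end{enumerate}
\item Close all open groups with the outer junction
\item Draw the shifts $u_g$, and output $y=Y(2\Lambda+1)\cdots Y(2\Lambda+n')$
\end{enumerate}
\end{algorithm}

Only the last step is randomized.

\begin{lemma}\label{lm:tame}
If $\gamma$ is small enough, then all groups of the layout are tame. Moreover, the $\rho$-group closed by an inner junction of rank $\rho$ has energy at least $1$.
\end{lemma}
\begin{proof}
Fix a level $s$ and write $|F|_s=2^{s/2}\|\nabla F\|$. We consider terms of two kinds.
\begin{enumerate}[label=(\roman*)]
\item Terms $\theta\,T_{0,s-1}\phi$, where $\nabla\phi$ is nonzero at no more than two points and has norm at most $\sqrt2$ there. The convolution kernel of $T_{0,s-1}$ has $\ell_2$ norm at most $2^{-(s-1)/2}$, so $|\theta\,T_{0,s-1}\phi|_s\lesssim\theta\le\alpha$.
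\item Terms $T_{r,s-1}N_h$, where $h$ is a tame group of level $r<s$. Lemma~\ref{lm:inj}(a) gives $\|N_h\|^2+4^r\|\nabla N_h\|^2\lesssim\alpha^22^r$. We use the bound on $\nabla N_h$ if $r=s-1$, and the bound on $N_h$ together with~\eqref{eq:grad} for $M_{s-1}$ if $r<s-1$. In both cases $|T_{r,s-1}N_h|_s\lesssim\alpha2^{(r-s)/2}$.
\end{enumerate}
An \emph{update} adds one term of kind (i), and at most one term of kind (ii) for each $r<s$. It changes $|\cdot|_s$ by $O(\alpha)$, which is at most $1/2$ if $\gamma$ is small enough.

We now argue by induction on the order in which groups are closed, taking lower levels first among groups closed together. Let $g$ be an $s$-group. When $g$ is opened, $\hat F_g$ is one update away from a constant, so its load is at most $1/2$. If $g$ stays open during an iteration of Step 2, then its load was below $2$ at the start of the iteration. The iteration writes at most one junction and one symbol, and closes at most one group of each lower level, so it applies one update to $\hat F_g$. Thus the load of $g$ never exceeds $5/2$.

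When $g$ is closed, $F_g$ is one update away from $\hat F_g$. This update accounts for the symbol of the new junction, and for the groups $h\prec g$ that close together with $g$. Hence $|F_g|_s\le3$, and $g$ is tame. If $g$ is the group selected in Step 2(a)i, then also $|F_g|_s\ge3/2$.
\end{proof}

\section{Analysis of the channel (proof of Theorem~\ref{th:channel})}\label{sec:analysis}
Let $P_s$ be $2^s$ times the number of $s$-groups, and let $P=\sum_sP_s$. Let $P^*$ be the sum of $2^\rho$ over the inner junctions, where $\rho$ is the rank. The number of $s$-groups is one more than the number of inner junctions of rank at least $s$, so
\begin{equation}\label{eq:P}
P\le2\Lambda+2P^* .
\end{equation}
Our aim is to show that $P^*\lesssim\Lambda$. Since all groups are tame, $\sum_ze_g(z)\le9\lambda_g$. Since ranges at one level are disjoint, Lemma~\ref{lm:inj}(a) gives
\begin{equation}\label{eq:Ns}
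\|N_s\|^2+4^s\|\nabla N_s\|^2\lesssim\alpha^2P_s .
\end{equation}

\subsection{Injections at different levels}
We first show that the lower levels, taken together, cannot concentrate much local energy in one place.

\begin{lemma}\label{lm:packing}
Let $\lambda=2^s$, and let $J$ be an interval of $3\lambda$ integers. Then $\sum_{h:\,s(h)<s}\sum_{z\in J}e_h(z)\lesssim\lambda$.
\end{lemma}
\begin{proof}
It suffices to bound the sum of $\lambda_h$ over the groups $h$ of level below $s$ whose range meets $J$. At each level, at most one range contains the right endpoint of $J$, and these groups contribute at most $\lambda$.

The ranges of the remaining groups end inside $J$. Classify these groups by the junction that follows them. The groups in one class have distinct levels, so they contribute at most $2\lambda_h$, where $h$ is the highest of them. The last $2\lambda_h\le\lambda$ positions of $I_h$ belong to that junction. They also lie in the interval obtained by extending $J$ to the left by $\lambda$. Distinct junctions are disjoint, so all the classes together contribute at most $4\lambda$.
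\end{proof}

\begin{lemma}\label{lm:cross}
$\sum_{1\le r<s\le L}|\ip{T_{r,s}N_r}{N_s}|\lesssim\alpha^2P$.
\end{lemma}
\begin{proof}
Write $\lambda=2^s$ and $\lambda'=2^r$. The operator $T_{r,s}$ is a convolution with a probability kernel that is supported in $[0,2\lambda)$ and bounded by $1/\lambda$. It commutes with the projections on sets of basis vectors of $H$. The values of $N_s$ involve only tuples whose key is some $\dif_C$, or is $\val_C$ for a $\lambda$-top cell $C$. Call a $\lambda$-top cell \emph{near} if $o_C\le\lambda$, and \emph{far} otherwise. We split each inner product into three parts according to the key.

\textit{Difference keys.} The function $N_r$ involves $\dif_C$ only if $|C^+|\le\lambda'$. By Lemma~\ref{lm:inj}(b), the projection of $N_s$ on these keys has squared norm $\lesssim\alpha^2(\lambda'/\lambda)P_s$. By~\eqref{eq:Ns}, this part of the inner product has absolute value $\lesssim\alpha^22^{(r-s)/2}\sqrt{P_rP_s}$.

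\textit{Far cells.} For an $r$-group $h$, put $\bar e_h(z)=\lambda^{-1}\sum_{z-2\lambda<z'\le z}e_h(z')$. Lemma~\ref{lm:inj}(c) and the Cauchy--Schwarz inequality give, for every cell $C$,
\begin{equation}\label{eq:smoothed}
\|T_{r,s}N_h^C(t)\|^2\lesssim\alpha^2(w_C/A)\,\bar e_h(t)\,\bar e_h(t+o_C).
\end{equation}
We have $\sum_t\bar e_h(t)\le18\lambda'$. By Lemma~\ref{lm:cells}(b), we also have $\sum_{C\ \lambda\text{-top}}w_C\,\bar e_h(t+o_C)\le12A\cdot9\lambda'/\lambda$ for every $t$. So the projection of $T_{r,s}N_h$ on the far keys has squared norm $\lesssim\alpha^2(\lambda'/\lambda)\lambda'$.

By Lemma~\ref{lm:inj}(c) and Observation~\ref{obs:support}, this projection vanishes unless $|I_h|>\lambda$. It also vanishes at $t$ unless $I_h$ meets $(t-2\lambda,t]$. For each $t$, at most three $r$-groups satisfy both conditions. The projection of $T_{r,s}N_r$ on the far keys therefore has squared norm $\lesssim\alpha^2(\lambda'/\lambda)P_r$. By~\eqref{eq:Ns}, this part too has absolute value $\lesssim\alpha^22^{(r-s)/2}\sqrt{P_rP_s}$.

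Since $\sqrt{P_rP_s}\le P_r+P_s$, the first two parts sum to $O(\alpha^2P)$ over all $r<s$.

\textit{Near cells.} Here we fix $s$ and treat all $r<s$ together. Let $C$ be near. By~\eqref{eq:smoothed} and Lemma~\ref{lm:packing} with $J=(t-2\lambda,t+\lambda]$, for every $t$ we have
\[
\sum_{h:\,s(h)<s}\|T_{s(h),s}N_h^C(t)\|\lesssim\alpha\sqrt{w_C/A}\sum_{h:\,s(h)<s}\bigl(\bar e_h(t)+\bar e_h(t+o_C)\bigr)\lesssim\alpha\sqrt{w_C/A}.
\]
On the other hand, Lemma~\ref{lm:inj}(c) gives
\[
\sum_{g:\,s(g)=s}\sum_t\|N_g^C(t)\|\lesssim\alpha\sqrt{w_C/A}\sum_{g:\,s(g)=s}\sum_t\bigl(e_g(t)+e_g(t+o_C)\bigr)\lesssim\alpha\sqrt{w_C/A}\;P_s .
\]
Thus the key $\val_C$ contributes $O(\alpha^2(w_C/A)P_s)$ in total. By Lemma~\ref{lm:cells}(b), the near cells have total weight at most $6A$. Summing over them and over $s$ gives $O(\alpha^2P)$.
\end{proof}

\subsection{The cost of the junctions}
\begin{lemma}\label{lm:cost}
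If $\gamma$ is small enough, then $P^*\lesssim\Lambda$ and $\|F_{L+1}\|^2+\Lambda^2\|\nabla F_{L+1}\|^2\lesssim\Lambda$.
\end{lemma}
\begin{proof}
Let $W_s=\|F_s\|^2-\|M_sF_s\|^2\ge0$ be the amount removed by averaging at level $s$. By~\eqref{eq:global},
\[
\|F_{L+1}\|^2+\sum_{s=1}^LW_s=\|F_1\|^2+\sum_{s=1}^L\bigl(2\ip{M_sF_s}{N_s}+\|N_s\|^2\bigr).
\]
The layout has length at most $n$, so $\|F_1\|^2\le\theta^2n\le\alpha^2n<2\Lambda$. Next, $M_sF_s=\theta\,T_{0,s}y_0+\sum_{r<s}T_{r,s}N_r$. The first term takes values in $\R^\Sigma$ and is orthogonal to $N_s$. Lemma~\ref{lm:cross} and~\eqref{eq:Ns} now give
\begin{equation}\label{eq:budget}
\|F_{L+1}\|^2+\sum_sW_s\lesssim\Lambda+\alpha^2P .
\end{equation}

The quantity $W_s$ is the sum over $z$ of the variance of $F_s(z-u)$, for $u$ uniform in $\{0,\dots,2^s-1\}$. Pairing each $u<2^{s-1}$ with $u+2^{s-1}$, and keeping only the variance within pairs, shows that
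\[
W_s\ge\tfrac14\|F_s-F_s(\cdot-2^{s-1})\|^2\ge\tfrac1{16}\|F_s-F_s(\cdot-2^s)\|^2=\tfrac1{16}\,4^s\|\nabla M_sF_s\|^2 ,
\]
where the last step is~\eqref{eq:grad}. With~\eqref{eq:global} and~\eqref{eq:Ns}, we get $4^{s+1}\|\nabla F_{s+1}\|^2\lesssim W_s+\alpha^2P_s$. Also $\|\nabla F_1\|^2\le4\|F_1\|^2$. Hence, by~\eqref{eq:budget},
\begin{equation}\label{eq:gradsum}
\sum_{s=1}^{L+1}4^s\|\nabla F_s\|^2\lesssim\Lambda+\alpha^2P .
\end{equation}

For $s\le L$, the function $\nabla F_s$ is the sum of the functions $\nabla F_g$ over the $s$-groups, and their supports are disjoint. So $4^s\|\nabla F_s\|^2=\sum_{g:\,s(g)=s}2^sE_g$. By Lemma~\ref{lm:tame}, each inner junction of rank $s$ closes its own $s$-group of energy at least $1$. Therefore~\eqref{eq:gradsum} gives $P^*\lesssim\Lambda+\alpha^2P$, and~\eqref{eq:P} turns this into $P^*\lesssim\Lambda+\alpha^2P^*$. Since $\alpha\le\gamma$, taking $\gamma$ small enough yields $P^*\lesssim\Lambda$ and $P\lesssim\Lambda$. The second claim now follows from~\eqref{eq:budget} and~\eqref{eq:gradsum}.
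\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:channel}]
\textit{The output is a subsequence.} After the shifts, an inner junction of rank $\rho$ has length less than $2^{\rho+2}$. Its symbol occurs at least $2^{\rho+2}$ times among the symbols of $c$ that were read to create it. So the part of $Y$ from the first core to the last one is always a subsequence of $c$.

The layout has length at least $n-4\sigma P^*-4\sigma\Lambda=n-O(\sigma\Lambda)$, and $\sigma\Lambda\le\gamma^2\eps n$. Also $\eps n\ge2$, so $n-n'=\lfloor\eps n\rfloor\ge\eps n/2$. For $\gamma$ small enough, the layout therefore has length at least $2\Lambda+n'$. The cores move to the right by less than $2\Lambda$, so the output window lies between the start of the first core and the end of the last one.

\textit{The cumulants.} Write $F=F_{L+1}$, and let $\Phi(c)=\Gamma_\Lambda F(2\Lambda)$. The formula for $\kappa(y;Q)$ follows from Lemma~\ref{lm:rep} and Lemma~\ref{lm:cells}(a). To bound the norm, write $F(z)=F(z')+(F(z)-F(z'))$ and average over $z-\Lambda<z'\le z$. This gives
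\[
\|F(z)\|^2\le\sum_{z-\Lambda<z'\le z}\Bigl(\frac2\Lambda\|F(z')\|^2+2\Lambda\|\nabla F(z')\|^2\Bigr).
\]
Lemma~\ref{lm:cells}(b,c) and Lemma~\ref{lm:cost} then give $\|\Phi(c)\|^2\lesssim A\bigl(\|F\|^2/\Lambda+\Lambda\|\nabla F\|^2\bigr)\lesssim A$.
\end{proof}

\section{Lower bounds for local decoding and local correction}\label{sec:lb}
We fix $\gamma$ small enough for Theorem~\ref{th:channel}, and turn to the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $K$ with the following property. For any decoders $D_1,\dots,D_k$ making at most $q$ adaptive queries each, there is a channel against which their advantage, for every $\Enc:\{-1,1\}^k\to\Sigma^n$, is at most
\[
\frac1{\sqrt k}\Bigl(\frac{\sigma q\log k}{\eps}\Bigr)^{Kq}.
\]
\end{theorem}

Either $q\ge\log k$, or the base of this power is at most $\sigma(\log k)^2/\eps$. Lemmas~\ref{lm:red} and~\ref{lm:lcc} therefore give the two results announced in the introduction.

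\begin{corollary}\label{cor:ldc}
Every $(q,\eps,\eta)$-deletion LDC, of any length, satisfies $\eta^2k\le(\sigma q\log k/\eps)^{2Kq}$. In particular, if $\sigma/\eps\le(\log k)^{O(1)}$ and $\eta\ge k^{-1/3}$, then $q=\Omega(\log k/\log\log k)$.
\end{corollary}

\begin{corollary}\label{cor:others}
For constant $\sigma$, $\eps$, $\eta$ and $\zeta$, insdel LCCs and strong relaxed insdel LDCs of any length require $\Omega(\log k/\log\log k)$ queries.
\end{corollary}

It remains to prove Theorem~\ref{th:main}. In the space $\bigoplus_{m=0}^q(G\otimes H)^{\otimes m}$, define
\[
\tilde\Phi(c)=\bigoplus_{m=0}^q\Phi(c)^{\otimes m},\qquad
\Psi(Q)=\sum_{B_1,\dots,B_m}\ \bigotimes_{l=1}^m\bigl(\beta(\min B_l)\otimes\psi(B_l)\bigr),\qquad
\Psi_i=\sum_Qp_i(Q)\Psi(Q).
\]
The middle sum is over all partitions of $Q$, with blocks listed by increasing minimum, and $\Psi(\emptyset)=1$. Let $y$ be the output of Algorithm~\ref{alg:channel} on $c$. Theorem~\ref{th:channel} and the first identity in~\eqref{eq:total} give $\E y^Q=\ip{\tilde\Phi(c)}{\Psi(Q)}$. By~\eqref{eq:poly},
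\begin{equation}\label{eq:inner}
\E D_i(y)=\ip{\tilde\Phi(c)}{\Psi_i},\qquad\text{with}\quad\|\tilde\Phi(c)\|\le A^{O(q)}.
\end{equation}
A single vector $\Psi(Q)$ can be very long, because deep cells have small weights. However, deep cells are rarely used, and this keeps $\Psi_i$ short.

\begin{lemma}\label{lm:bob}
$\|\Psi_i\|\le(\sigma qA/\theta)^{O(q)}$ for every $i\in[k]$.
\end{lemma}
\begin{proof}
The empty pattern contributes at most $\sigma^q$. For a pattern of size $1\le a\le q$, number its positions in increasing order and expand $\psi$ recursively in $\Psi(Q)$. The resulting terms are indexed by the rooted forests with leaves $1,\dots,a$ in which every internal vertex has at least two children. Such a forest has fewer than $2a$ vertices, so there are at most $(2a)^{2a}$ of them.

Fix $a$, a forest, and one of the $\sigma^a$ sequences of labels. Let $\mathcal Q$ be the set of patterns in $[n']$ with this size and these labels. For $Q\in\mathcal Q$, the term of the forest is $\theta^{-j}$ times the image of $\beta(d_1(Q))\otimes\dots\otimes\beta(d_a(Q))$ under an isometric embedding of $G^{\otimes a}$. The exponent $j\le2a-1$ and the embedding do not depend on $Q$, and each $d_l(Q)$ belongs to $\Delta(Q)$. By the triangle inequality, it suffices to show that
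\[
v=\sum_{Q\in\mathcal Q}p_i(Q)\,\beta(d_1(Q))\otimes\dots\otimes\beta(d_a(Q))
\qquad\text{satisfies}\qquad\|v\|^2\le2^{a+1}\sigma^{2q}A^a .
\]

For a tuple of cells $\mathbf C=(C_1,\dots,C_a)$, put $w(\mathbf C)=\prod_lw_{C_l}$. Let $\mu(\mathbf C)$ be the sum of $|p_i(Q)|$ over the patterns $Q\in\mathcal Q$ with $d_l(Q)\in C_l$ for all $l$. Each tuple accounts for $2^a$ coordinates of $v$, so
\[
\|v\|^2\le2^a\sum_{\mathbf C}\mu(\mathbf C)^2/w(\mathbf C).
\]
Let $r$ be the largest depth of a cell in $\mathbf C$. By~\eqref{eq:poly}, the definition of $\nu$, and~\eqref{eq:mass},
\[
\mu(\mathbf C)\le\sigma^q\min\{1,2^{R-r}\}\le\sigma^q\,2^{(R-r)/R}\le2\sigma^q\,w(\mathbf C)^2 .
\]
The last step holds because the depths of the cells add up to at most $qr$. Finally, an integer lies in at most one cell of each depth, and so
\[
\|v\|^2\le2^{a+1}\sigma^q\sum_{\mathbf C}\mu(\mathbf C)\,w(\mathbf C)\le2^{a+1}\sigma^q\sum_{Q\in\mathcal Q}|p_i(Q)|\,A^a\le2^{a+1}\sigma^{2q}A^a .\qedhere
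\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose first that $\alpha^2n<2$, so that $n\lesssim\sigma/\eps$. We use the channel that outputs the first $n'$ symbols. For a fixed $y$, the sum $\sum_ix_i\,\E D_i(y)$ has independent, centered terms bounded by $1$. By the maximal inequality for sub-Gaussian variables, its maximum over the at most $\sigma^n$ strings $y$ has expectation at most $\sqrt{2kn\ln\sigma}$. The advantage is therefore at most $\sqrt{2n\ln\sigma/k}$, which is within the claimed bound.

Otherwise we use Algorithm~\ref{alg:channel}. The vectors $\Psi_i$ do not depend on $x$, and the signs $x_i$ are independent. By~\eqref{eq:inner} and the Cauchy--Schwarz inequality, the advantage is
\[
\frac1k\,\E_x\Bigl\langle\tilde\Phi(\Enc(x)),\sum_ix_i\Psi_i\Bigr\rangle
\le\frac{A^{O(q)}}k\Bigl(\E_x\Bigl\|\sum_ix_i\Psi_i\Bigr\|^2\Bigr)^{1/2}
=\frac{A^{O(q)}}k\Bigl(\sum_i\|\Psi_i\|^2\Bigr)^{1/2}.
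\]
By Lemma~\ref{lm:bob}, this is at most $(\sigma qA/\theta)^{O(q)}/\sqrt k$. Both $A$ and $1/\theta$ are bounded by a fixed power of $\sigma q\log k/\eps$, and the theorem follows.
\end{proof}

\end{document}
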